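\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bq}{{\mathbf q}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
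\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{A Riemann--Hilbert theorem for holonomic $\cD$--modules
in Gevrey classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the morphisms between two holonomic $\cD$--modules, in
any dimension, after extension of scalars to the infinite order
operators of Gevrey class $s$. They are the morphisms between the
perverse sheaves of solutions that respect a truncated Stokes
filtration on generic vanishing cycles. These data therefore determine
the irregularity complex of order $s$ along every smooth hypersurface.
We apply the result to the hypergeometric systems of affine monomial
curves.
\end{abstract}

\section*{Introduction}

We prove a Riemann--Hilbert theorem for each Gevrey order
$1\leq s\leq\infty$. Let $X$ be a complex manifold of dimension $n$.
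Between the sheaf $\cD$ of differential operators on $X$ and the sheaf
$\cD^\infty$ of operators of infinite order there is a scale of rings
$$\cD=\cD(\infty)\subset\cD(s)\subset\cD(1)=\cD^\infty .$$
The ring $\cD(s)$ acts on the Gevrey series of order at most $s$ along
any smooth hypersurface. Hence all the solutions of a holonomic module
$\cM$ in such series depend only on
$\cM(s):=\cD(s)\otimes_\cD\cM$. The problem is to say which
information about $\cM$ is kept by $\cM(s)$.

For an ordinary differential equation both Gevrey solutions and
classification are well understood. J.P. Ramis \cite{Ramis} showed
that the Gevrey filtration of the formal solutions jumps at the slopes
of the Newton polygon. The equation itself is determined by its local
system of solutions and their Stokes filtration (see \cite{DMR}).

In several variables Z. Mebkhout \cite{Me2} defined the irregularity
complexes $\Irr^{(s)}_Y(\cM)$ along a smooth hypersurface $Y$ and
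proved that they are perverse. Y. Laurent and Z. Mebkhout \cite{LM}
identified their jumps with the algebraic slopes. M.C.
Fern\'andez-Fern\'andez and F.J. Castro-Jim\'enez \cite{FC} computed
these complexes, at all points, for the hypergeometric system of an
affine monomial curve. For other hypergeometric systems see
\cite{F}, \cite{BF} and \cite{Tan}.

The modules $\cM(s)$ are understood at the two ends of the scale. For
$s=1$, M. Kashiwara and T. Kawai \cite{KK} and Z. Mebkhout \cite{Me1}
proved that $\cM(1)$ is equivalent to the perverse sheaf $\Sol(\cM)$
of holomorphic solutions, so that all irregularity is lost. For
$s=\infty$, A. D'Agnolo and M. Kashiwara \cite{DK} recover $\cM$ from
an enhanced ind-sheaf. Their proof rests on the resolution of turning
points by K. Kedlaya \cite{Ke} and T. Mochizuki \cite{Mo}. For
$1<s<\infty$ the closest result we know is due to N. Honda
\cite{Honda}: if the irregularity of $\cM$ is small enough with
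respect to $s$, then $\cM$ becomes isomorphic to a regular module over
the Gevrey operators.

Here we treat every $s$ and every pair of holonomic modules. At a
generic point $p$ of the characteristic variety, the vanishing cycles
of $\Sol(\cM)$ form a finite dimensional space $V_p(\cM)$. Its
elements have Laplace transforms that grow like $e^q$, where $q$ is a
Puiseux polynomial of degree less than $1$ in the cotangent variable.
We filter $V_p(\cM)$ by this growth, ignoring the terms of $q$ of
degree less than $1/s$. Our main result (Theorem \ref{RH}) is the
equality
$$\Hom_{\cD(s)}(\cM(s),\cN(s))=
\left\{\varphi:\Sol(\cN)\to\Sol(\cM)\ \middle|\
\begin{array}{c}\varphi\text{ respects}\\ \text{these filtrations}
\end{array}\right\}.$$
It is enough to test the condition on one circle of covectors in each
irreducible component of the characteristic varieties. No condition
appears at turning points or at singular points of these varieties.
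We also recover $\cN(s)$ explicitly from the same data (Theorem
\ref{reconstruction}). For $s=\infty$ this reconstructs any holonomic
module without ind-sheaves and without resolving turning points.

Section \ref{symbols} recalls the Gevrey operators and their symbols.
In Section \ref{stokes} we construct the filtrations and compute
$\cN(s)$ microlocally at generic points. Section \ref{general}
contains the two main theorems and their consequences for Gevrey
indices and irregularity complexes. Section \ref{curve} treats
monomial curves.

The reduction to generic points through the vanishing of local
cohomology is an idea of \cite[Ch. I]{KK}; for Gevrey classes compare
\cite{Honda}. Conjugation by exponentials of operators of order less
than $1$ goes back to \cite{SKK} and was developed by T. Aoki
\cite{A2}. What allows us to compare two irregular modules is that
this conjugation preserves every Gevrey class, including those that do
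not contain the exponential (Lemma \ref{conjugation}).

\section{Gevrey operators and symbols}\label{symbols}

We write $\pi:S^*X\to X$ for the real cosphere bundle, $P^*X$ for the
projective cotangent bundle, and $\varpi:S^*X\to P^*X$ for the
projection, whose fibers are circles. The sheaves $\cE$ of
microdifferential operators and $\cE^\RR$ of holomorphic microlocal
operators \cite{SKK} are regarded as sheaves on $S^*X$. We put
$1/\infty=0$.

\begin{definition}
An $s$--weight is a nondecreasing function
$w:\RR_{\geq0}\to\RR_{\geq0}$ with $w(r)=o(r^{1/s})$ if $s<\infty$,
and $w(r)=O(\log r)$ if $s=\infty$.
\end{definition}

Choose local coordinates $(x,\xi)$ and let $p\in S^*X$. Consider the
functions that are holomorphic, for large $|\xi|$, in a conic
neighborhood of $p$. Those bounded by $e^{w(|\xi|)}$ for some
$s$--weight $w$ form the stalk at $p$ of a sheaf $\cS(s)$. Those that
are $O(e^{-c|\xi|})$ for some $c>0$ form a subsheaf $\cS^-$. We use
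the symbol calculus of K. Kataoka and T. Aoki (\cite{A1}, \cite{AHY})
in the following form.

\begin{enumerate}
\item[(S1)] The total symbol is an isomorphism
$\cE^\RR\simeq\cS(1)/\cS^-$. It extends the usual total symbol on
$\cD^\infty$, and it sends a section of $\cE$ to the class of a
function asymptotic to its formal symbol.
\item[(S2)] Products, changes of coordinates and transposition are
given by the classical series, such as
$\sum_\gamma\partial_\xi^\gamma P\,\partial_x^\gamma Q/\gamma!$ for
the product. This means that for every small $\theta>0$ the resulting
symbol differs by $O(e^{-c|\xi|})$, for some $c>0$, from the sum of
the terms with $|\gamma|\leq\theta|\xi|$. The formal identities
between these series hold in $\cS(1)/\cS^-$.
\end{enumerate}

By Cauchy's inequalities, a term with $|\gamma|=k$ is at most
$(Ck/|\xi|)^k$ times the suprema of the given symbols at nearby points
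with comparable $|\xi|$. For small $\theta$ these factors are
summable. Hence
$$\cE(s):=\cS(s)/\cS^-$$
is a subring of $\cE(1)=\cE^\RR$ that contains $\cE$ and does not
depend on the coordinates.

\begin{definition}
$\cD(s)$ is the subring of $\cD^\infty$ formed by the operators that
lie in $\cE(s)$ at every point of $S^*X$ above their domain.
\end{definition}

Thus $\cD(\infty)=\cD$. For $s<\infty$, an operator
$\sum a_\alpha(x)\partial^\alpha$ is in $\cD(s)$ if and only if, on
each compact set and for every $\varepsilon>0$,
\begin{equation}\label{coef}
|a_\alpha|\leq C_\varepsilon\,\varepsilon^{|\alpha|}/|\alpha|!^{\,s}.
\end{equation}

For holonomic modules $\cM$, $\cN$ and
$\Sol(\cN):=\RR\cH om_\cD(\cN,\cO_X)$, there are natural isomorphisms
(\cite[Ch. I, Sec. 4]{KK}, \cite{Me1})
\begin{equation}\label{classical}
\begin{gathered}
\cN(1)\simeq\RR\cH om_\CC(\Sol(\cN),\cO_X),\\
\Hom_{\cD(1)}(\cM(1),\cN(1))\simeq\Hom(\Sol(\cN),\Sol(\cM)).
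\end{gathered}
\end{equation}

\section{Stokes filtrations on vanishing cycles}\label{stokes}

We fix a finite family of holonomic $\cD$--modules. Let $\Lambda$ be
the union of their characteristic varieties, with the zero section
removed. Its image $P\Lambda\subset P^*X$ has pure codimension $n$.

\subsection{Symbols along a conormal bundle}

Coordinates $x=(x',x'')$ are {\em adapted} at a point of $P\Lambda$
if, near that point, $\tau:=\xi_n$ does not vanish and
$\Lambda=(x''=0,\ \xi'=0)$ is the conormal bundle of $Z=(x''=0)$. They
exist outside a nowhere dense analytic subset of $P\Lambda$. We put
$$\lambda=(x',\xi''),\quad\nu=(\xi',x''),\quad
T=(\partial_{x'},x''),\quad
\delta=(\partial/\partial x',-\partial/\partial\xi'').$$
The operators $T_1,\ldots,T_n$ commute. The classes of the symbols
that depend only on $\lambda$ form commutative subrings
$\cC(s)\subset\cE(s)$ and $\cR\subset\cE$, and
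$[T_i,a]=\delta_ia$ for $a\in\cC(1)$. In this Section we work with
stalks at a point $p$ above $P\Lambda$.

It is convenient to write the $T_i$ on the right. The corresponding
symbol of $P$ is
$P^\flat=\exp(-\partial_{x''}\cdot\partial_{\xi''})P$. This is the
transposition series of (S2) in the variables $x''$ alone, so
$P\mapsto P^\flat$ is a bijection of $\cS(s)/\cS^-$ for every $s$. For
$a\in\cC(1)$ we have, in the sense of (S2),
\begin{equation}\label{mixed}
(aP)^\flat=aP^\flat,\qquad(PT_i)^\flat=\nu_iP^\flat,\qquad
(Pa)^\flat=\sum_\gamma\frac1{\gamma!}\,
\partial_\nu^\gamma P^\flat\;\delta^\gamma a .
\end{equation}

\begin{lemma}\label{koszul}
The Koszul complex of right multiplication by $T_1,\ldots,T_n$ on
$\cE(s)$ is a resolution of $\cC(s)$, through the map
$P\mapsto P^\flat|_{\nu=0}$.
\end{lemma}

\begin{proof}
By (\ref{mixed}) it is the Koszul complex of multiplication by
$\nu_1,\ldots,\nu_n$. The maps $f\mapsto f|_{\nu_i=0}$ and
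$f\mapsto(f-f|_{\nu_i=0})/\nu_i$ preserve $\cS(s)$ and $\cS^-$, by the
maximum principle. They give the usual contracting homotopy.
\end{proof}

In particular $\cC(s)$ is a left $\cE(s)$--module. The module
$\cC(1)=\cE^\RR/\sum\cE^\RR T_i$ is the module $\cC^\RR_{Z|X}$ of
holomorphic microfunctions along $Z$ \cite{SKK}, represented by their
Laplace transforms.

We use the coordinates $(u,\tau)$ on $\Lambda$, where
$u=(x',\xi''/\tau)$ are coordinates on $P\Lambda$. An {\em exponent}
is a finite sum $q=\sum_dc_d(u)\tau^d$ with $c_d$ holomorphic and $d$
rational, $0<d<1$. Its degree is the largest $d$ that occurs, and
$\deg0=-\infty$.

\begin{lemma}\label{conjugation}
For every exponent $q$ and every $1\leq s\leq\infty$ we have
$\cE(s)\,e^q=e^q\,\cE(s)$ in $\cE(1)$.
\end{lemma}

\begin{proof}
Let $P\in\cE(s)$. Write $\gamma=(\gamma',\gamma'')$ according to the
two groups of variables, and put $k=|\gamma|$. There are a constant
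$C$ and an $s$--weight $w$ such that, near $p$,
$$|\partial_\nu^\gamma P^\flat|\leq
\gamma!\,C^k|\xi|^{-|\gamma'|}e^{w(|\xi|)} .$$
Put $\rho=2eC$ and let $1\leq k\leq\theta|\xi|$, with $\rho\theta$
small. Consider the polydisc centered at $\lambda$ with radii
$\rho k/|\xi|$ in $x'$ and $\rho k$ in $\xi''$. On it $q$ varies by
$O(\rho k|\xi|^{\deg q-1})$, which is at most $k$ for large $|\xi|$.
Since $\gamma!\leq k^k$, Cauchy's inequalities give
$$|\delta^\gamma e^q|\leq
\gamma!\,(\rho k)^{-k}|\xi|^{|\gamma'|}e^k|e^q|\leq
(e/\rho)^k|\xi|^{|\gamma'|}|e^q| .$$
So the term of index $\gamma$ in the series (\ref{mixed}) for
$(Pe^q)^\flat$ is at most $2^{-k}e^{w}|e^q|$. As
$e^{-q}\cS^-=\cS^-$, we get $e^{-q}(Pe^q)^\flat\in\cS(s)$, that is,
$Pe^q\in e^q\cE(s)$. The same statement for $-q$ gives the opposite
inclusion.
\end{proof}

It follows that $e^q\cC(s)$ is an $\cE(s)$--submodule of $\cC(1)$. We
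write $q\leq_sq'$ at $p$ if $e^{q-q'}\in\cS(s)_p$. Suppose that $q-q'$
has leading term $c(u)\tau^d$ and that $c$ does not vanish at $p$.
Then
\begin{equation}\label{order}
q\leq_sq'\text{ at }p\iff d<1/s\ \text{ or }\
\operatorname{Re}(c\,\tau^d)<0\text{ at }p.
\end{equation}
Indeed, if this real part is zero at $p$, it is positive at points
arbitrarily close to $p$.

\subsection{Good points}

\begin{definition}\label{good}
A point of $P\Lambda$ is good if it has a neighborhood with adapted
coordinates such that the following holds at every $p$ above this
neighborhood, for every module $\cN$ in the family.
\begin{enumerate}
\item[a)] There are a column $g$ of $\mu\geq0$ generators of
$\cE_p\otimes_\cD\cN$ and $\mu\times\mu$ matrices $A_i$ over $\cR$
with $T_ig=A_ig$. The matrices $T_i-A_i$ commute, and their Koszul
complex is a free resolution of $\cE_p\otimes_\cD\cN$.
\item[b)] There are a diagonal matrix $\bq$ of exponents
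$q_1,\ldots,q_\mu$ and a matrix $H\in GL_\mu(\cC(\infty))$ such that
$W=He^{\bq}$ satisfies $\delta_iW=A_iW$ over $\cC(1)$. The $q_k$ are
called the exponents of $\cN$.
\item[c)] If $q\neq q'$ are taken among $0$ and the exponents of the
modules in the family, then the leading coefficient of $q-q'$ does not
vanish at $p$.
\end{enumerate}
\end{definition}

We define {\em thin} closed subsets of open sets of $P\Lambda$ by
induction. The empty set is thin of level $0$. A closed set is thin of
level $r+1$ if locally, after a nowhere dense analytic set has been
removed, it is thin of level $r$. A thin set is nowhere dense, and
its complement in an irreducible component of $P\Lambda$ is connected.

\begin{proposition}\label{generic}
The points that are not good form a thin subset of $P\Lambda$.
\end{proposition}

\begin{proof}
Good points form an open set, so we may work locally in adapted
coordinates.

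{\em Step 1.-} Let $\cE_j$ and $\cR_j$ denote the operators of order
at most $j$, and let $\cL$ be a coherent $\cE_0$--lattice in
$\cE\otimes_\cD\cN$. The sheaf $\cL/\cE_{-1}\cL$ is coherent on $P^*X$
and supported on $P\Lambda$. It is therefore coherent over
$\cR_0/\cR_{-1}=\cO_{P\Lambda}$, and it is locally free once a nowhere
dense analytic set is removed.

The finiteness theorem for microdifferential modules says that $\cL$
is finite over $\cR_0$ when $\cL/\cE_{-1}\cL$ is finite over
$\cR_0/\cR_{-1}$ (\cite[Ch. II, Sec. 3.5]{SKK}; see also
\cite[Sec. 4]{KV}, after a partial Legendre transformation). By
Nakayama's lemma, a lift $g$ of a basis generates $\cL$ over $\cR_0$.
Taking principal symbols in a relation shows that $g$ is a basis.

Write $T_ig=A_ig$. The order of $A_i$ is at most that of $T_i$. Its
symbol $\sigma(A_i)$ of that order is nilpotent, because $\nu_i$
vanishes on $\Lambda$. The relations $T_iT_jg=T_jT_ig$ read
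\begin{equation}\label{integrable}
\delta_iA_j+A_jA_i=\delta_jA_i+A_iA_j ,
\end{equation}
so the $T_i-A_i$ commute. Their principal symbols $\nu_i-\sigma(A_i)$
are monic in distinct variables. Hence the Koszul complex of these
symbols resolves the graded module of $\cE\otimes_\cD\cN$, and the
Koszul complex of the $T_i-A_i$ resolves the module itself. This
proves a).

{\em Step 2.-} Write the system $\delta_if=A_if$ as
$$df=\Big(\Theta_0\,d\tau+\sum_{j\geq1}\Theta_j\,du_j\Big)f .$$
By (\ref{integrable}) it is an integrable formal meromorphic
connection along $\tau=\infty$. Outside a nowhere dense analytic set,
such a connection has a good formal decomposition after a ramification
of $\tau$ (\cite[Sec. 3.2]{Ma}, \cite{Ke}). We apply this to the
direct sum of the trivial connection and the connections of all our
modules. This provides the exponents and c). Their degrees are less
than $1$, because $\Theta_0$ has order at most $0$ and its term of
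order $0$ is nilpotent.

Now represent the $\Theta_j$ by holomorphic symbols near $p$. The
sectorial existence theorem with parameters \cite{Si} lifts the formal
reduction of the single equation $\partial_\tau f=\Theta_0f$ to a
conic neighborhood of $p$. It gives a fundamental matrix
$W_0=G\tau^Le^{\bq}$, where $L$ is constant and $G$ is asymptotic to
an invertible formal matrix. Hence $H_0=G\tau^L$ and its inverse have
polynomial growth.

{\em Step 3.-} We correct $W_0$ so that it solves the other equations.
Put
$$\Gamma_j=W_0^{-1}(\partial_{u_j}W_0-\Theta_jW_0).$$
The curvature of the system is in $\cS^-$ and $W_0^{\pm1}$ has entries
in $\cS(1)$, so $\partial_\tau\Gamma_j\in\cS^-$. Therefore
$\Gamma_j\equiv\Gamma_j^0(u)$ modulo $\cS^-$, and the system
$\partial_{u_j}C=-\Gamma_j^0C$ is integrable. Moreover
$$e^{\bq}\Gamma_je^{-\bq}=H_0^{-1}\partial_{u_j}H_0
+\partial_{u_j}\bq-H_0^{-1}\Theta_jH_0$$
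has polynomial growth. By c) and (\ref{order}), the $(k,l)$ entry of
$\Gamma_j^0$ vanishes identically unless $q_k\leq_\infty q_l$ at $p$.
The matrices with this pattern of zeros form an algebra. Let $C(u)$ be
the solution of the system above that equals the identity at $p$. It
takes values in the invertible elements of that algebra. Then $W=W_0C$
and $H=H_0e^{\bq}Ce^{-\bq}$ satisfy b).
\end{proof}

\subsection{The filtration of order $s$}

Let $p$ lie above a good point and put
$$V_p(\cN):=\Hom_\cD(\cN_{\pi(p)},\cC(1))
=\cH^{\operatorname{codim}Z}(\mu_Z\Sol(\cN))_p ,$$
where $\mu_Z$ is Sato's microlocalization. This is the space of
vanishing cycles of $\Sol(\cN)$ at $p$. Each $v\in V_p(\cN)$ extends
linearly to $\cE(1)\otimes_\cD\cN$, and so it can be evaluated on
$\cN(1)$. A morphism $\varphi:\Sol(\cN)\to\Sol(\cM)$ induces a map
$\varphi_p:V_p(\cN)\to V_p(\cM)$. If $f:\cM(1)\to\cN(1)$ corresponds
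to $\varphi$ by (\ref{classical}), then $\varphi_p(v)=v\circ f$.

\begin{definition}
The Stokes filtration of order $s$ is the family of subspaces, indexed
by the exponents $q$,
$$F^s_qV_p(\cN):=\{v\in V_p(\cN)\mid
v(\cN_{\pi(p)})\subset e^q\cC(s)\}.$$
\end{definition}

Let $v_k\in V_p(\cN)$ be the solution that sends $g$ to the $k$-th
column of $W$.

\begin{proposition}\label{local}
Let $p$ lie above a good point and let $1\leq s\leq\infty$.
\begin{enumerate}
\item[i)] The complex $\cE(s)_p\otimes^{\mathbb L}_\cD\cN$ is
concentrated in degree $0$, and $(v_1,\ldots,v_\mu)$ maps it
isomorphically onto $\bigoplus_ke^{q_k}\cC(s)$.
\item[ii)] The $v_k$ form a basis of $V_p(\cN)$, and $F^s_qV_p(\cN)$
is spanned by those with $q_k\leq_sq$.
\end{enumerate}
\end{proposition}

\begin{proof}
i) Since $\cE$ is flat over $\cD$, this complex is the Koszul complex
of the $T_i-A_i$, acting on the right on the rows $\cE(s)^\mu$. By b)
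we have $(T_i-A_i)W=WT_i$. Right multiplication by $W$ therefore
identifies it with the Koszul complex of the $T_i$ on
$$\cE(s)^\mu W=\bigoplus_k\cE(s)e^{q_k}=\bigoplus_ke^{q_k}\cE(s).$$
The last equality is Lemma \ref{conjugation}. We conclude by Lemma
\ref{koszul}.

ii) If $v\in V_p(\cN)$, the column $W^{-1}v(g)$ is killed by all the
$\delta_i$ in $\cC(1)$, so it is constant. Thus the $v_k$ form a
basis. By i), $v_k\in F^s_q$ when $q_k\leq_sq$. Conversely, let
$v=\sum c_kv_k\in F^s_q$. As $e^q\cC(s)$ is an $\cE(s)$--module, it
contains the entries $c_ke^{q_k}$ of $v(H^{-1}g)$. So $c_k\neq0$
implies $q_k\leq_sq$.
\end{proof}

By (\ref{order}), the filtration of order $\infty$ is a Stokes
filtration in the usual sense. The filtration of order $s$ is obtained
from it by identifying the exponents whose difference has degree less
than $1/s$. For $s=1$ it is trivial.

\section{The case of a general holonomic module}\label{general}

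Let $\cM$ and $\cN$ be holonomic $\cD$--modules. The variety $\Lambda$
and the good points are those of the family $\{\cM,\cN\}$. The main
results of the paper are the following two theorems.

\begin{theorem}\label{RH}
For $1\leq s\leq\infty$ the natural map
$$\Hom_{\cD(s)}(\cM(s),\cN(s))\longrightarrow
\Hom(\Sol(\cN),\Sol(\cM))$$
is injective. For a morphism $\varphi:\Sol(\cN)\to\Sol(\cM)$ the
following conditions are equivalent:
\begin{enumerate}
\item[i)] $\varphi$ belongs to the image of this map.
\item[ii)] $\varphi_p(F^s_qV_p(\cN))\subset F^s_qV_p(\cM)$ for every
$p$ above a good point and every exponent $q$.
\item[iii)] Each irreducible component of $P\Lambda$ contains a good
point such that the inclusions in ii) hold on the circle above it.
\end{enumerate}
In particular $\cM(s)\simeq\cN(s)$ if and only if there is an
isomorphism $\Sol(\cN)\simeq\Sol(\cM)$ that identifies the Stokes
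filtrations of order $s$.
\end{theorem}

\begin{theorem}\label{reconstruction}
For $1\leq s\leq\infty$ we have:
\begin{enumerate}
\item[i)] $\Tor^\cD_j(\cD(s),\cN)=0$ for $j\geq1$, and
$\cN(s)\to\cN(1)$ is injective.
\item[ii)] A local section $m$ of
$\cN(1)=\RR\cH om_\CC(\Sol(\cN),\cO_X)$ belongs to $\cN(s)$ if and
only if $v(m)\in e^q\cC(s)$ for all $q$ and all $v\in F^s_qV_p(\cN)$,
whenever $\varpi(p)$ is good and $m$ is defined at $\pi(p)$.
\end{enumerate}
\end{theorem}

The proofs combine Proposition \ref{local} with two properties of the
sheaf of right $\cE$--modules
$$\cK(s):=\cE(1)/\cE(s)=\cS(1)/\cS(s).$$
Its direct image on $X$ is $\cD(1)/\cD(s)$ (Corollary \ref{image}),
and thin sets carry none of its local cohomology in low degrees (Lemma
\ref{depth}).

\subsection{Reduction to good points}

Let $U$ be a coordinate chart and let $B=\CC^n\cup S^{2n-1}$ be the
radial compactification of the $\xi$--space. Holomorphic functions on
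$U\times\CC^n$ with the growth that defines $\cS(s)$ form a sheaf on
$U\times B$. Its restriction to $S^*U=U\times S^{2n-1}$ is $\cS(s)$,
and we keep the same notation for it.

\begin{lemma}\label{acyclic}
Let $K\subset U\times B$ be a compact set having a basis of open
neighborhoods whose traces on $U\times\CC^n$ are pseudoconvex. Then
$H^i(K,\cS(s))=0$ for $i>0$.
\end{lemma}

\begin{proof}
Let $\cL^j$ be the sheaf on $U\times B$ of the $(0,j)$--forms $f$ on
$U\times\CC^n$ such that $(|f|^2+|\bar\partial f|^2)e^{-w(|\xi|)}$ is
integrable near each point of $U\times B$, for some $s$--weight $w$.
These sheaves are fine. By the mean value inequality, the kernel of
$\bar\partial$ on $\cL^0$ is $\cS(s)$.

Let $f$ be a $\bar\partial$--closed section of $\cL^j$ near $K$, with
$j>0$. By compactness, one weight $w$ works on a pseudoconvex
neighborhood. We may suppose that $w(|\xi|)$ is plurisubharmonic. For
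$s=\infty$ we take a multiple of $\log(2+r^2)$. For $s<\infty$ we
replace $w$ by the larger $s$--weight
$\int_1^{e\max(r,1)}w(t)\,dt/t$, which is convex in $\log r$.
H\"ormander's theorem \cite[Th. 4.4.2]{Hor} solves $\bar\partial h=f$
in $L^2$ for the weight $e^{-w}(1+|x|^2+|\xi|^2)^{-2}$, so that $h$ is
a section of $\cL^{j-1}$. When $K$ is a point, this shows that
$\cL^\bullet$ is a resolution of $\cS(s)$. For general $K$ it then
proves the lemma.
\end{proof}

\begin{corollary}\label{image}
$\RR\pi_*\cK(s)\simeq\cD(1)/\cD(s)$ as right $\cD$--modules.
\end{corollary}

\begin{proof}
Take $K=\{x\}\times B$. Then $\Gamma(K,\cS(s))=\cD(s)_x$, and the
quotient $\cS(1)/\cS(s)$ is supported on $S^*U$.
\end{proof}

\begin{lemma}\label{depth}
If $\Sigma\subset P\Lambda$ is thin, then
$\cH^i_{\varpi^{-1}\Sigma}(\cK(s))=0$ for $i\leq n$.
\end{lemma}

\begin{proof}
The assertion is local and passes to closed subsets. By the triangle
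of local cohomology, it holds for $\Sigma$ if it holds for a closed
subset of $\Sigma$ and for the complement of that subset. We use
induction on the level, and then on the dimension of the analytic sets
involved. This reduces us to a submanifold
$\Sigma=(z_1=\cdots=z_c=0)$ with $c\geq n+1$, where $z$ are local
coordinates on $P^*X$.

Let $K$ be the product of a closed polydisc in $z$ and a small closed
arc in $\arg\tau$. For small $r>0$ put $K_{r,j}=K\cap(|z_j|\geq r)$
and $K_r=\bigcup_{j\leq c}K_{r,j}$. Lemma \ref{acyclic} applies to $K$
and to all the intersections of the $K_{r,j}$. On each of these sets,
$\cK(s)$ is therefore acyclic, and its sections are classes of
sections of $\cS(1)$. So the relative cohomology
$H^\bullet(K,K_r;\cK(s))$ is computed by the augmented \v Cech complex
of this closed covering.

The splitting of a Laurent series in $z_j$ into its negative and
nonnegative parts is given by Cauchy integrals at fixed $\tau$. It
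preserves both $\cS(1)$ and $\cS(s)$. These splittings decompose the
\v Cech complex according to the set $J$ of variables with negative
powers. The summand indexed by $J$ is exact unless
$J=\{1,\ldots,c\}$, and in that case it lies in degree $c$.

The $K_r$ exhaust $K\setminus\varpi^{-1}\Sigma$. Passing to the
derived inverse limit, the cohomology of the pair
$(K,K\setminus\varpi^{-1}\Sigma)$ vanishes in degrees less than $c$.
It remains to let $K$ shrink to a point.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{reconstruction}]
Let $\Sigma$ be the set of points of $P\Lambda$ that are not good, and
consider
$$\cG=\cK(s)\otimes^{\mathbb L}_{\pi^{-1}\cD}\pi^{-1}\cN .$$
This complex vanishes outside $\varpi^{-1}P\Lambda$, because $\cK(s)$
is an $\cE$--module. Above a good point, Proposition \ref{local} shows
that it is concentrated in degree $0$, with stalk
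\begin{equation}\label{stalk}
\cG_p\simeq\bigoplus_k\cC(1)/e^{q_k}\cC(s).
\end{equation}

Locally $\cN$ has a resolution of length $n$ by direct summands of
finite free modules, since the stalks of $\cD$ have global dimension
$n$ \cite{Bj}. By Proposition \ref{generic} and Lemma \ref{depth}, the
complex $\RR\Gamma_{\varpi^{-1}\Sigma}\,\cG$ lies in degrees $\geq1$.
Let $j$ be the inclusion of the complement of $\varpi^{-1}\Sigma$. The
triangle
$$\RR\Gamma_{\varpi^{-1}\Sigma}\,\cG\longrightarrow\cG\longrightarrow
\RR j_*j^{-1}\cG\stackrel{+1}{\longrightarrow}$$
shows that $\cG$ has no cohomology in negative degrees. Hence $\cG$ is
a sheaf, and it has no nonzero section supported on
$\varpi^{-1}\Sigma$.

By Corollary \ref{image},
$$(\cD(1)/\cD(s))\otimes^{\mathbb L}_\cD\cN\simeq\RR\pi_*\cG .$$
The left side lies in degrees $\leq0$ and the right side in degrees
$\geq0$, so both lie in degree $0$. Thus $\cN(s)\to\cN(1)$ is
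injective, with cokernel $\pi_*\cG$. Also
$\Tor_j(\cD(s),\cN)=\Tor_j(\cD(1),\cN)$ for $j\geq1$ and all $s$, and
the case $s=\infty$ shows that these sheaves vanish. This proves i).

A section $m$ lies in $\cN(s)$ if and only if its image in $\cG$ is
zero. We have seen that this can be tested above the good points.
There, by (\ref{stalk}), it means that $v_k(m)\in e^{q_k}\cC(s)$ for
all $k$. By Proposition \ref{local} ii), this is the condition in ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{RH}]
We have
$$\Hom_{\cD(s)}(\cM(s),\cN(s))=\Hom_\cD(\cM,\cN(s))\subset
\Hom_\cD(\cM,\cN(1)),$$
and the last space is $\Hom(\Sol(\cN),\Sol(\cM))$ by
(\ref{classical}). This proves injectivity. The map is given by
extension of scalars, so it is compatible with composition.

Let $f$ correspond to $\varphi$. Condition i) says that
$f(\cM)\subset\cN(s)$. By Theorem \ref{reconstruction} this holds if
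and only if $(v\circ f)(\cM)\subset e^q\cC(s)$ for all $p$ and $q$ as
in ii) and all $v\in F^s_qV_p(\cN)$. This is condition ii).

It remains to deduce ii) from iii). By Proposition \ref{local}, the
inclusions in ii) hold at $p$ if and only if $f$ maps $\cM_{\pi(p)}$
into $\cE(s)_p\otimes\cN$. This condition does not depend on the
adapted coordinates. Let $v'_l$ and $q'_l$ be the basis and the
exponents of $\cM$ at $p$, and write
$\varphi_p(v_k)=\sum_l\varphi_{lk}v'_l$. The same bases and the same
constants $\varphi_{lk}$ can be used at all points near $p$. There the
condition reads
\begin{equation}\label{matrix}
\varphi_{lk}\neq0\ \Longrightarrow\ q'_l\leq_sq_k .
\end{equation}

Let $\Omega$ be the set of good points such that (\ref{matrix}) holds
on the whole circle above them. It is open, by (\ref{order}) and the
compactness of the circle. Let $u_0$ be a good point in its closure,
and let $p$ be the point above $u_0$ with $\arg\tau=\vartheta_0$.
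Suppose that $\varphi_{lk}\neq0$ and that $q'_l-q_k$ has leading term
$c(u)\tau^d$ with $d\geq1/s$. For $u\in\Omega$ near $u_0$, and
$\vartheta$ in a fixed interval around $\vartheta_0$, we have
$\operatorname{Re}(c(u)e^{id\vartheta})<0$. In the limit
$\operatorname{Re}(c(u_0)e^{id\vartheta})\leq0$ on this interval.
Since $c(u_0)\neq0$ and $d>0$, the inequality is strict at
$\vartheta_0$. Thus $u_0\in\Omega$.

The good points of an irreducible component form a connected set. So
if $\Omega$ contains one of them, it contains them all.
\end{proof}

\subsection{Gevrey index and irregularity complexes}

We call $\varphi$ an {\em $s$--morphism} if it satisfies the
conditions of Theorem \ref{RH}.

\begin{corollary}\label{index}
Assume that $\Lambda$ has finitely many irreducible components. The
set of $s$ for which $\varphi$ is an $s$--morphism is either
$[1,\infty]$ or an interval $[1,s_0)$ with $s_0$ rational. In the
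second case $1/s_0=\deg(q'-q)$ for an exponent $q'$ of $\cM$ and an
exponent $q$ of $\cN$.
\end{corollary}

\begin{proof}
Choose one good point in each component. On the circles above them,
consider the differences $q'_l-q_k$ that violate (\ref{matrix}) for
$s=\infty$. If there are none, $\varphi$ is an $s$--morphism for all
$s$. Otherwise let $d$ be their largest degree. By (\ref{order}),
condition (\ref{matrix}) holds on all these circles exactly when
$s<1/d$.
\end{proof}

The implication from ii) to i) in the next statement is, up to
normalizations, the theorem of Honda \cite{Honda}.

\begin{corollary}\label{regular}
The following conditions are equivalent:
\begin{enumerate}
\item[i)] $\cM(s)\simeq\cN(s)$ for some regular holonomic module $\cN$.
\item[ii)] All the exponents of $\cM$ have degree less than $1/s$.
\end{enumerate}
\end{corollary}

\begin{proof}
A regular module has a lattice that is stable under the operators of
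order $1$ whose symbol vanishes on $\Lambda$ \cite{KK}. For that
lattice $\Theta_0=O(1/\tau)$, so all its exponents are zero. There is
a regular $\cN$ with $\Sol(\cN)\simeq\Sol(\cM)$ \cite{KK}. Any such
isomorphism identifies the filtrations of order $s$ if and only if
$q\leq_s0$ and $0\leq_sq$ for every exponent $q$ of $\cM$. By
(\ref{order}) this is condition ii).
\end{proof}

Let $Y$ be a smooth hypersurface, locally given by $x_n=0$. Recall
that $\cO_{\widehat{X|Y}}(s)$ is the sheaf of the series
$\sum f_kx_n^k$ such that $\sum f_kx_n^k/k!^{s-1}$ converges. One puts
$\cQ_Y(s)=\cO_{\widehat{X|Y}}(s)/\cO_{X|Y}$ and
$\Irr_Y^{(s)}(\cM)=\RR\cH om_\cD(\cM,\cQ_Y(s))$.

\begin{corollary}\label{irr}
An $s$--morphism $\Sol(\cN)\to\Sol(\cM)$ induces, functorially,
morphisms
$$\Irr_Y^{(s')}(\cN)\longrightarrow\Irr_Y^{(s')}(\cM)$$
for every smooth hypersurface $Y$ and every $s'\leq s$. In particular,
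$\Sol(\cM)$ and its Stokes filtrations of order $s$ determine these
complexes on the whole of $Y$. The same holds for the solution
complexes with values in $\cO_{\widehat{X|Y}}(s')$.
\end{corollary}

\begin{proof}
Let $s'<\infty$ and let $f$ be a series with
$|f_k|\leq C^{k+1}k!^{s'-1}$. On a smaller polydisc, the $k$-th
coefficient of $\partial^\alpha f$ is bounded by
$C_1^{k+|\alpha|+1}k!^{s'-1}|\alpha|!^{s'}$. By (\ref{coef}), the ring
$\cD(s')\supset\cD(s)$ acts on $\cO_{\widehat{X|Y}}(s')$ and on
$\cQ_Y(s')$. This is also true for $s'=\infty$. If $\mathcal F$ is
either sheaf, Theorem \ref{reconstruction} i) gives
$\RR\cH om_\cD(\cM,\mathcal F)=
\RR\cH om_{\cD(s)}(\cM(s),\mathcal F)$. Now apply Theorem \ref{RH}.
\end{proof}

\section{The case of a monomial curve}\label{curve}

Let $A=(a_1\;\cdots\;a_n)$ be a row of integers with $n\geq2$,
$0<a_1<\cdots<a_n$ and $\gcd(a_1,\ldots,a_n)=1$. We put $a=a_n$ and
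$E=\sum a_ix_i\partial_i$. For $\beta\in\CC$ let $\cM_A(\beta)$ be the
quotient of $\cD_{\CC^n}$ by the left ideal generated by the toric
ideal $I_A$ and $E-\beta$. Its characteristic variety consists of the
zero section and the conormal bundle of $Y=(x_n=0)$. Let $\Delta$ be
the set formed by the least element of $\NN A$ in each class modulo
$a$.

\begin{theorem}\label{curvethm}
Let $1\leq s\leq\infty$.
\begin{enumerate}
\item[i)] If $s<a_n/a_{n-1}$ then, for all $\beta\in\CC$,
$$\cM_A(\beta)(s)\simeq\bigoplus_{\omega\in\Delta}
\frac{\cD(s)}{\cD(s)\,(\partial_1,\ldots,\partial_{n-1},\,
ax_n\partial_n+\omega-\beta)} .$$
If $s\geq a_n/a_{n-1}$, then $\cM_A(\beta)(s)$ is not isomorphic to
$\cN(s)$ for any regular holonomic $\cN$.
\item[ii)] Let $\beta\notin\ZZ$ and let $(A',\beta')$ be another pair
as above, with the same $n$. Then
$\cM_A(\beta)(s)\simeq\cM_{A'}(\beta')(s)$ if and only if $a_n=a'_n$,
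$\beta-\beta'\in\ZZ$, and $a_i=a'_i$ whenever
$\max(a_i,a'_i)\geq a_n/s$.
\item[iii)] If $\beta\notin\ZZ$, the algebra of endomorphisms of
$\cM_A(\beta)(s)$ has dimension $\gcd\{a_i\mid a_i\geq a_n/s\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
i) The ring $\CC[\partial]/I_A=\CC[\NN A]$ is free over
$\CC[\partial_n]$, with a basis of monomials $g_\omega$ of degrees
$\omega\in\Delta$. So $\cM_A(\beta)$ is presented by the column
$g=(g_\omega)$ and the relations
$$\partial_ig=B_i(\partial_n)g\quad(i<n),\qquad(E+J-\beta)g=0 .$$
Here $J=\operatorname{diag}(\omega)$, and the $(\omega,\omega')$ entry
of $B_i(\tau)$ is $\tau^m$ if $\omega+a_i=\omega'+ma$ and is zero
otherwise. The $B_i$ commute, and $\tau^{-J/a}B_i\tau^{J/a}$ is
$\tau^{a_i/a}$ times a permutation matrix. Hence
$$U=\exp\Big(\sum_{i<n}x_iB_i(\partial_n)\Big)$$
and its inverse have entire symbols, bounded by
$C|\tau|^C\exp(C|\tau|^{a_{n-1}/a})$ for $|\tau|\geq1$, locally in
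$x$. Their entries are in $\cD(s)$ when $s<a/a_{n-1}$.

We have $(\partial_i-B_i)U=U\partial_i$ for $i<n$. The bracket with
$E$ multiplies the $(\omega,\omega')$ entry of $x_iB_i$ by
$\omega'-\omega$, and the bracket with $J$ multiplies it by
$\omega-\omega'$. So $U$ commutes with $E+J$, and the generators
$U^{-1}g$ give the stated isomorphism.

In particular $V_p(\cM_A(\beta))$ has dimension $a$. For
$\ell\in\ZZ$ put $\log t_\ell=(\log\tau+2\pi i\ell)/a$. Since $x_n$
acts on $\cC(1)$ as $-\partial/\partial\tau$, the formulas
$$v_\ell(g_\omega)=t_\ell^{\,\omega-\beta-a}\,e^{q_\ell},\qquad
q_\ell=\sum_{i<n}x_it_\ell^{\,a_i}$$
define solutions. The matrix $(t_\ell^{\,\omega-\beta-a})$, with
$\omega\in\Delta$ and $0\leq\ell<a$, is a constant Vandermonde matrix
up to diagonal factors, and it lies in $GL_a(\cC(\infty))$. Thus
$v_0,\ldots,v_{a-1}$ is a basis as in Proposition \ref{local} ii),
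with exponents $q_\ell$ of degree $a_{n-1}/a_n$. Corollary
\ref{regular} completes the proof of i).

ii) and iii) Let $\beta\notin\ZZ$. By i), $\Sol(\cM_A(\beta))$ is a
sum of $a$ non-isomorphic simple perverse sheaves. They are the
extensions by zero of the local systems spanned by the
$x_n^{(\beta-\omega)/a}$. The morphisms between two such sums are the
linear maps between their vanishing cycles that commute with the
monodromy $v_\ell\mapsto v_{\ell+1}$.

Since $v_{\ell+a}=e^{-2\pi i\beta}v_\ell$, an isomorphism in ii)
forces $a'_n=a$ and $\beta-\beta'\in\ZZ$. Assume these two conditions,
and let $v'_\ell$, $q'_\ell$ correspond to $(A',\beta')$. The
morphisms of perverse sheaves are then the maps
$$v'_\ell\longmapsto\sum_{j=0}^{a-1}c_j\,v_{\ell+j},\qquad c_j\in\CC.$$
By Theorem \ref{RH}, such a map is an $s$--morphism if and only if
$q_{\ell+j}\leq_sq'_\ell$ for all $\ell$ whenever $c_j\neq0$.

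If $q_{\ell+j}-q'_\ell\neq0$, its leading term is $c(x)t_\ell^{\,b}$
with $0<b<a$, where $b$ and $c$ do not depend on $\ell$. These terms
add up to zero for $\ell=0,\ldots,a-1$, so their real parts cannot all
be negative. The condition on $j$ is therefore
$\deg(q_{\ell+j}-q'_\ell)<1/s$. Comparing the coefficients of the
$x_i$, it says that $a_i=a'_i$ and $a\mid ja_i$ whenever
$\max(a_i,a'_i)\geq a/s$.

If one of these equalities fails, the only $s$--morphism is zero. If
they all hold, the map $v'_\ell\mapsto v_\ell$ and its inverse are
$s$--morphisms, and the number of admissible $j$ is
$\gcd\{a_i\mid a_i\geq a/s\}$.
\end{proof}

\begin{remark}
Part i) and Corollary \ref{irr} explain the vanishing of
$\Irr_Y^{(s)}(\cM_A(\beta))$ for $s<a_n/a_{n-1}$ proved in \cite{FC}.
That ratio is the only slope along $Y$. By part ii), for
$\beta\notin\ZZ$ the modules $\cM_A(\beta)(s)$ detect all the ratios
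$a_n/a_i$, one after the other.
\end{remark}

\section*{Conclusions}

1) For every holonomic module $\cM$ and every $1\leq s\leq\infty$, the
module $\cM(s)$ is recovered from $\Sol(\cM)$ and the Stokes
filtrations of order $s$ on its generic vanishing cycles. Morphisms
are detected on one circle for each component of the characteristic
variety (Theorems \ref{RH} and \ref{reconstruction}). The same data
determine the irregularity complexes of order at most $s$ along all
smooth hypersurfaces (Corollary \ref{irr}).

2) For an affine monomial curve and $\beta\notin\ZZ$, the module
$\cM_A(\beta)(s)$ retains exactly the class of $\beta$ modulo $\ZZ$
and the entries $a_i\geq a_n/s$ (Theorem \ref{curvethm}).

3) Theorem \ref{RH} is a statement of full faithfulness for modules.
We have not characterized the filtered perverse sheaves that come from
holonomic modules, and we have not described the higher extension
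groups over $\cD(s)$.

\end{document}
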